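\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sm}{\smallsetminus}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Contractible varieties that are not chain connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field of characteristic other than 2, and in every dimension from 15 on, there is a smooth affine hypersurface that is $\A^1$-contractible although no affine line defined over its function field passes through its generic point. Thus a smooth $\A^1$-connected variety need not be $\A^1$-chain connected, even over the complex numbers. The examples are not retracts of affine space, contain no cylinder and admit no nontrivial additive group action. We also exhibit a smooth affine variety whose $\A^1$-connected components are not computed by any finite iterate of the functor of naive components.
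\end{abstract}
\maketitle

\section{Introduction}
In the homotopy theory of schemes founded by Morel and Voevodsky \cite{MV}, the affine line takes the place of the unit interval, and a smooth variety $X$ over a field $k$ can be connected in two senses. It is \emph{$\A^1$-connected} if the sheaf $\pi_0^{\A^1}(X)$ is a point. It is \emph{$\A^1$-chain connected} if, for each finitely generated separable extension $K/k$, the set $X(K)$ is nonempty and any two of its elements are joined by a chain of maps $\A^1_K\to X$. The second property implies the first. Asok and Morel proved the converse for proper $X$, and conjectured it for all smooth $X$ as part of \cite[Conj.~2.2.8]{AM}. We show that it fails over $\mathbb{C}$, and that it fails for varieties with the $\A^1$-homotopy type of a point.

\medskip
\textbf{Theorem:} Let $k$ be a field of characteristic not 2, and let $n\geq 15$. There is a smooth irreducible hypersurface $X\subset\A^{n+1}_k$, with function field $K$, such that $X$ is $\A^1$-contractible and every $K$-morphism $\A^1_K\to X_K$ passing through the generic point of $X$ is constant. In particular, $X$ is not $\A^1$-chain connected.
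\medskip

The conjecture of Asok and Morel also predicted that $\pi_0^{\A^1}(X)$ equals the sheaf $\cS(X)$ of naive components. That statement was disproved by Balwe, Hogadi and Sawant \cite{BHS}. For connectedness itself, two kinds of counterexample have been available. There are singular complex varieties, such as those of Gupta \cite{Gu}. There are also smooth varieties over fields that are not algebraically closed, namely anisotropic groups \cite{BS} and affine quadrics \cite{BG}; these become chain connected over the algebraic closure. As far as I know, the case of smooth varieties over an algebraically closed field has remained open. In that case Choudhury and Roy \cite{CR} proved that an $\A^1$-connected variety is $\A^1$-uniruled, so that its generic point lies on a line defined over a \emph{finite extension} of $K$. The theorem says that the extension cannot be omitted.

The known $\A^1$-contractible varieties owe their contractibility to a good supply of lines. Those of Asok and Doran \cite{AD} are quotients of affine spaces by unipotent groups, and the hypersurfaces of Dubouloz--Fasel \cite{DF} and Dubouloz--Ghosh \cite{DG} carry actions of the additive group. (See \cite{AO} for a survey, and \cite{DPO} for chain connectedness in this setting.) Neither mechanism is present in our examples; see Prop.~\ref{conseq}.

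We obtain $X$ from an affine space by affine modification, and the absence of lines comes from a rescaling argument. If one modifies a variety along a divisor, a line through the generic point of the result can be magnified until it becomes a line through the generic point of the divisor. So we need a divisor without such lines. Ours is fibred over a base built from a surface of tom Dieck and Petrie \cite{tDP}, and its generic fibre has no such lines because a Pfister form is anisotropic. Homotopy purity shows that the modification does not change the stable homotopy type. The delicate point is that $X$ is simply connected, and here we use that a Pfister form is hyperbolic as soon as it is isotropic.

One can try to repair the naive notion by iterating the functor $\cS$. Balwe and Gupta \cite{BG} ask whether, for a given variety, finitely many iterations compute $\pi_0^{\A^1}$ on fields. The closing section gives a negative answer. The following questions are left open.

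$\bullet$ What is the least dimension in which the theorem holds? Does it hold in characteristic 2?

$\bullet$ Are any two \emph{closed} points of a smooth $\A^1$-connected complex variety joined by a chain of affine lines?

\section{Stiff modifications}
Throughout, $k$ has characteristic other than 2, and varieties are integral. We write $\HH(S)$ for the $\infty$-category of $\A^1$-invariant Nisnevich sheaves of spaces on smooth $S$-schemes. Schemes and other sheaves are regarded as objects of $\HH(S)$ by localization. A map of pointed spaces is a \emph{stable equivalence} if it induces an equivalence of $S^1$-suspension spectra; for unpointed spaces one first adds a base point. The sphere $\Gm$ is never inverted.

Let $Y$ be a scheme over a field $K$. Call $y\in Y(K)$ \emph{isolated} if every $K$-morphism $\A^1_K\to Y$ sending $0$ to $y$ is constant. Call an affine $k$-variety $Y$ \emph{stiff} if its generic point is an isolated point of $Y_{k(Y)}$. The first lemma is an algebraic form of the rescaling of Brody and Zalcman; for related arguments on polynomial curves, see \cite{JL}.

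\begin{lemma}\label{rescale}
Let $\cO$ be a discrete valuation ring with fraction field $K$ and residue field $L$. Let $\cY$ be an affine $\cO$-scheme of finite type, and $y\in\cY(\cO)$. If the reduction of $y$ is isolated in $\cY_L$, then $y$ is isolated in $\cY_K$.
\end{lemma}

\begin{proof}
Embed $\cY$ in $\A^N_\cO$, and suppose that $\gamma(\tau)=y+\sum_{j\geq1}c_j\tau^j$, with $c_j\in K^N$, is a nonconstant map to $\cY_K$. Let $\mu=\min_j v(c_j)/j$, where $v(c_j)$ is the least valuation of an entry of $c_j$. Choose $e\geq1$ with $e\mu\in\mathbb{Z}$, and a uniformizer $\pi$. Then $\cO'=\cO[\pi^{1/e}]$ is a discrete valuation ring with the same residue field $L$. The coefficients of $\gamma(\pi^{-\mu}\tau)$ lie in $\cO'$, and some coefficient of a positive power of $\tau$ is a unit. Its reduction is a nonconstant map $\A^1_L\to\cY_L$ sending $0$ to the reduction of $y$.
\end{proof}

Taking $\cO=L[s]_{(s)}$ and a constant family, we see that isolated points stay isolated under finitely generated purely transcendental extensions.

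Parts (a) and (b) of the next proposition belong to the standard theory of affine modifications; see Kaliman--Zaidenberg \cite{KZ} and Dubouloz--Pauli--{\O}stv{\ae}r \cite{DPO}.

\begin{prop}\label{modif}
Let $Y$ be a smooth affine variety and $f,g\in\cO(Y)$. Suppose that the scheme $\Delta=\{f=0\}$ is smooth and irreducible of codimension 1, and that the scheme $Z=\{f=g=0\}$ is smooth of pure codimension 2. Put
\[ M=M(Y;f,g)=\{fw=g\}\subset Y\times\A^1 . \]

\textup{(a)} $M$ is a smooth affine variety, and $M\to Y$ is birational.

\textup{(b)} If $\PP^1\wedge Z_+\to\PP^1\wedge\Delta_+$ is a stable equivalence, so is $M\to Y$.

\textup{(c)} If $\Delta$ is stiff, so is $M$.
\end{prop}

\begin{proof}
(a) The open set $\{f\neq0\}$ of $M$ is $Y\sm\Delta$, and the subscheme $\{f=0\}$ is $Z\times\A^1$. Along the latter $w\,df-dg$ does not vanish. So $M$ is smooth of pure dimension $\dim Y$, and $Y\sm\Delta$ is dense in it.

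(b) It is enough that $M/(Y\sm\Delta)\to Y/(Y\sm\Delta)$ be a stable equivalence. The map $M\to Y$ is transverse to $\Delta$. By homotopy purity \cite[\S3, Thm.~2.23]{MV}, which is natural for transverse maps, the map of quotients is $\PP^1\wedge(Z\times\A^1)_+\to\PP^1\wedge\Delta_+$.

(c) Let $\cO$ be the local ring of $Y$ at the generic point of $\Delta$. Its fraction field is $K=k(M)$ and its residue field is $L=k(\Delta)$. Let $y_0\in Y(\cO)$ be the tautological point, so that $\pi=f(y_0)$ is a uniformizer. Consider the $\cO$-scheme
\[ \cY=\{(y,u,w')\in (Y\times\A^2)_\cO \;:\; f(y)=\pi u,\ \ uw'=g(y)\}. \]
The substitution $w=w'/\pi$ identifies $\cY_K$ with $M_K$, and the generic point of $M$ with the $\cO$-point $(y_0,1,g(y_0))$. The special fibre is
\[ \cY_L=\{(y,u,w') : y\in\Delta_L,\ uw'=g(y)\}. \]
Along a map $\A^1_L\to\cY_L$ through the reduction of our point, $y$ is constant because $\Delta$ is stiff. Then $uw'$ is a constant, which is nonzero because $Z\neq\Delta$. So $u$ and $w'$ are constant too. Now apply Lemma~\ref{rescale}.
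\end{proof}

Here are the examples. Let $m=5$, unless $k$ has characteristic 5, in which case let $m=7$. Fix $r\geq1$. In the $15+r$ variables
\[ a=(a_1,a_2,a_3),\quad b=(b_1,\dots,b_r),\quad t=(t_1,t_2,t_3),\quad v,\quad x=(x_1,\dots,x_7),\quad w \]
define polynomials
\begin{align*}
h(t)&=\frac{(1+t_1t_2)^2-(1+t_1t_3)^m}{t_1}-1,\\
\delta&=a_1a_2a_3\,b_1\cdots b_r,\qquad\qquad f=v\,h(\delta t_1,\delta t_2,\delta t_3)-\delta t_1,\\
Q&=1+a_1x_1^2+a_2x_2^2+a_3x_3^2+a_1a_2x_4^2+a_1a_3x_5^2+a_2a_3x_6^2+a_1a_2a_3x_7^2 .
\end{align*}
Thus $Q=q_a(1,x)$, where $q_a$ is the Pfister form $\langle1,a_1\rangle\otimes\langle1,a_2\rangle\otimes\langle1,a_3\rangle$.

\begin{thm}\label{main}
The hypersurface
\[ X=\{\,b_1=x_7+w\,f\,Q\,\}\subset\A^{15+r} \]
is a smooth variety. It is stiff and $\A^1$-contractible.
\end{thm}

\emph{Plan of the proof.} Two rounds of Prop.~\ref{modif} show that $X$ is smooth, stiff and stably trivial. We then prove that $X$ is simply connected by examining its fibres over the space of $(a,b,t,v)$, and conclude by Morel's Hurewicz theorem. The starting point is the tom Dieck--Petrie surface $W=\{h=0\}\subset\A^3$ of \cite{tDP}. Since $h(0,t_2,t_3)=2t_2-mt_3-1$, the subscheme $E=\{t_1=0\}$ of $W$ is an affine line, and $h(0)=-1$.

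\begin{lemma}\label{surface}
$W$ is a smooth rational stiff surface, and $\PP^1\wedge E_+\to\PP^1\wedge W_+$ is a stable equivalence.
\end{lemma}

We defer the proof to the end of the section.

\begin{prop}\label{stable}
$X$ is a smooth stiff variety, and $X\to\Spec k$ is a stable equivalence.
\end{prop}

\begin{proof}
Let $P=\A^{3+r}$ have coordinates $(a,b)$. With a new variable $\lambda$, put
\[ G=\{b_1=x_7+\lambda Q\}\subset P\times\A^7\times\A^1,\qquad H=\{\lambda=0\}\subset G. \]
Eliminating $b_1$ shows that $G$ and $H$ are affine spaces. For $Y$ any one of $P$, $G$, $H$, let
\[ B_Y=\{f=0\}\subset Y\times\A^4,\qquad\text{so that}\qquad B_Y=M\big(Y\times\A^3;\,h(\delta t),\,\delta t_1\big). \]
Write $Y_\delta$ for the nonempty open set $\{\delta\neq0\}$ of $Y$. Since $h(0)\neq0$, the divisor $\{h(\delta t)=0\}$ lies over $Y_\delta$. The substitution $t\mapsto\delta t$ identifies it with $Y_\delta\times W$, and the centre of the modification with $Y_\delta\times E$. By Lemma~\ref{surface} and Prop.~\ref{modif}, $B_Y$ is a smooth variety of dimension $\dim Y+3$, stably equivalent to a point.

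Next, we have
\[ X=M(G\times\A^4;\,f,\,\lambda), \]
with divisor $B_G$ and centre $B_H$. The inclusion $B_H\to B_G$ is a stable equivalence by what has just been shown. So $X$ is a smooth variety, stably equivalent to the affine space $G\times\A^4$. By Prop.~\ref{modif}(c), it remains to prove that $B_G$ is stiff.

The variety $P_\delta\times W$ is stiff, since $P_\delta$ is a split torus and the generic point of $W$ stays isolated over $k(W)(a,b)$. Hence $B_P$ is stiff. Its function field is $k(a,b,t)$, and that of $B_G$ is $K=k(a,b,t,x)$, because one can solve for $\lambda$ where $Q\neq0$. Consider a map $\A^1_K\to B_G$ sending $0$ to the generic point. Its projection to $B_P$ is constant, as $K$ is purely transcendental over $k(B_P)$. Its other coordinates satisfy
\[ \lambda(\tau)\,q_a(1,x(\tau))=b_1-x_7(\tau),\qquad\lambda(0)\neq0 . \]
The form $q_a$ is anisotropic over $K$: on a vector of polynomials in $a_1,a_2,a_3$, the leading monomials of its nonzero terms have different exponents modulo 2, and cannot cancel. So if $x(\tau)$ had degree $d>0$, the left side would have degree at least $2d$, and the right side at most $d$. Thus $x$ is constant, and then so is $\lambda$.
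\end{proof}

We turn to simple connectivity. An object of $\HH(S)$ is \emph{1-truncated} if its spaces of sections have no homotopy above degree 1. Call a map $u$ in $\HH(S)$ a \emph{1-equivalence} if $\Map(u,\cB)$ is an equivalence for every 1-truncated $\cB$, and call an object \emph{1-trivial} if its map to $S$ is a 1-equivalence. The 1-equivalences have the 2-of-3 property and are closed under colimits and cobase change. They are preserved by every pullback $p^*$, and by $p_\sharp$ for smooth $p$, because the right adjoints of these functors preserve 1-truncated objects. A double suspension of a pointed space is 1-trivial. An example is $\A^3\sm0\simeq\Sigma^2\Gm^{\wedge3}$.

\begin{lemma}\label{codim}
Let $Y$ be smooth over a field, and let $U_0\subset\dots\subset U_l=Y$ be open subsets such that each $U_i\sm U_{i-1}$, with its reduced structure, is smooth of codimension at least 2. If $U_0$ is 1-trivial, so is $Y$.
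\end{lemma}

\begin{proof}
By purity, $U_i/U_{i-1}$ is the Thom space of a vector bundle of rank at least 2. A trivializing cover writes it as a colimit of pointed double suspensions, so it is 1-trivial. If $U_{i-1}$ is 1-trivial, then $U_i\to U_i/U_{i-1}$ is a 1-equivalence by cobase change.
\end{proof}

The next lemma says that 1-triviality can be checked on fibres; compare \cite{DMO} for contractibility. It rests on three published facts. Let $i:Z\to S$ be a closed immersion with open complement $U$.

(i) For $\cY\in\HH(S)$, the map $\cY\amalg_{\cY\times U}U\to i_*i^*\cY$ is an equivalence. This is the gluing theorem \cite[\S3, Thm.~2.21]{MV}.

(ii) The functor $i_*:\HH(Z)\to\HH(S)$ preserves weakly contractible colimits \cite[\S4]{Ho2}.

(iii) If $S$ is reduced, $\eta$ is a generic point of $S$ and $V$ is smooth of finite type over $S$, then $(\eta^*\cY)(V_\eta)\simeq\colim\cY(V_{U'})$, where $U'$ runs over the open neighbourhoods of $\eta$ \cite[Appendix~C]{Ho1}.

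\begin{lemma}\label{fibres}
Let $S$ be reduced and of finite type over a field $K$. Let $Y\to S$ be smooth of finite type, and suppose that $Y_s$ is 1-trivial in $\HH(\kappa(s))$ for every point $s\in S$. Then $Y$ is 1-trivial in $\HH(S)$. In particular, if $S$ is smooth over $K$, then $Y\to S$ is a 1-equivalence in $\HH(K)$.
\end{lemma}

\begin{proof}
Let $Y\to\cY$ be the universal map to a 1-truncated object of $\HH(S)$, and let $\eta$ be a generic point of $S$. The object $\eta^*\cY$ is 1-truncated by (iii), and is 1-equivalent to $Y_\eta$. Hence it is terminal. Applying (iii) with $V=S$ and $V=Y$, we find a neighbourhood $U$ of $\eta$ such that $Y_U\to\cY|_U$ factors through $U$. This map is a 1-equivalence with 1-truncated target, so the identity of $\cY|_U$ factors through $U$ as well. Thus $\cY|_U$ is terminal, and $Y_U\to U$ is a 1-equivalence, in $\HH(U)$ and hence in $\HH(S)$.

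Let $Z$ be the reduced complement of $U$. By (i), $Y\to i_*Y_Z$ is a 1-equivalence. By Noetherian induction we may assume that $Y_Z$ is 1-trivial in $\HH(Z)$, and we must deduce that $i_*Y_Z\to i_*Z=S$ is a 1-equivalence.

Since $i_*\varnothing=U$, fact (ii) shows that $i_*:\HH(Z)\to\HH(S)_{U/}$ preserves all colimits. So it has a right adjoint $R$. Let $\cB\in\HH(S)$ be 1-truncated. For each $\beta:U\to\cB$ the object $R(\beta)$ is 1-truncated. The map $\Map(S,\cB)\to\Map(i_*Y_Z,\cB)$ lies over $\Map(U,\cB)$, and on the fibres over $\beta$ it is
\[ \Map(Z,R(\beta))\longrightarrow\Map(Y_Z,R(\beta)), \]
which is an equivalence.
\end{proof}

The fibres that concern us are those of $G\to P$. In the last step of the following proof we collapse the part of a sheaf where a quadratic form is isotropic. The device is Voevodsky's \v{C}ech scheme of a quadric, used as in Vishik's isotropic motives \cite{Vi}.

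\begin{lemma}\label{pfister}
Let $K$ be a field of characteristic not 2, and let $a\in K^3$ and $c\in K$. The smooth locus $F^\circ$ of
\[ F=\{(x,\lambda) : x_7+\lambda\, q_a(1,x)=c\}\subset\A^8_K \]
is 1-trivial.
\end{lemma}

\begin{proof}
(a) If $a_1a_2a_3=0$, then $x_7$ does not occur in $q_a$, and $F\cong\A^7$. From now on $a_1a_2a_3\neq0$.

(b) Suppose that $q_a$ is isotropic. Being a Pfister form, it is then hyperbolic \cite[Ch.~X]{La}. By Witt cancellation there are linear coordinates $(y,z,u)\in\A^3\times\A^3\times\A^1$ on the $x$-space in which $q_a(0,x)=y\cdot z-u^2$. Write $x_7=\alpha\cdot y+\beta\cdot z+\gamma u$. The nonzero isotropic vectors span the $x$-space and form one orbit of the orthogonal group, so we may arrange that $\beta\neq0$. The equation of $F$ becomes
\[ (\lambda y+\beta)\cdot z+\lambda(1-u^2)+\alpha\cdot y+\gamma u=c . \]
The open set $U=\{\lambda y+\beta\neq0\}$ of $F$ lies in $F^\circ$. It is a Zariski locally trivial $\A^2$-bundle over $\{(\lambda,y,u):\lambda y+\beta\neq0\}$. The latter is smooth over the $\lambda$-line, with fibres isomorphic to $\A^4$ or $(\A^3\sm0)\times\A^1$. So $U$ is 1-trivial by Lemma~\ref{fibres}.

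On $F\sm U$ we have $\lambda\neq0$ and $y=-\beta/\lambda$. The vector $z$ is arbitrary, and $\mu=\lambda u$ satisfies
\[ \lambda^2-\mu^2+\gamma\mu-c\lambda=\alpha\cdot\beta . \]
This conic is smooth, or is a pair of lines meeting in a rational point. So $F^\circ\sm U$ has at most two smooth strata, of dimension at most 4, while $F^\circ$ has dimension 7. By Lemma~\ref{codim}, $F^\circ$ is 1-trivial.

(c) Suppose that $q_a$ is anisotropic. Let $D\subset\PP^7_K$ be the smooth quadric $q_a=0$, and let $\cC$ be the image of $D\to\Spec K$ as a Nisnevich sheaf. It is the homotopy colimit of the \v{C}ech nerve $D^{\bullet+1}$. For a smooth $K$-scheme $Y$ put
\[ Y^\flat=Y\amalg_{Y\times\cC}\cC . \]
This pushout of sheaves is a homotopy pushout, since $Y\times\cC\to Y$ is a monomorphism.

The form $q_a$ is isotropic over every residue field of $D^j$, for $j\geq1$. By (b) and Lemma~\ref{fibres}, each projection $F^\circ\times D^j\to D^j$ is a 1-equivalence. Hence so are $F^\circ\times\cC\to\cC$ and $F^\circ\to(F^\circ)^\flat$. In the same way $\A^7\to(\A^7)^\flat$ is a 1-equivalence. It now suffices to show that $(F^\circ)^\flat\cong(\A^7)^\flat$.

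The open set $V=\{q_a(1,x)\neq0\}$ of $\A^7$ is also an open set of $F^\circ$, by solving for $\lambda$. The stalk of $Y^\flat$ at a henselian local ring $\cO$ is a point if $D(\cO)\neq\varnothing$, and is $Y(\cO)$ otherwise. In the second case $q_a$ is anisotropic over the residue field of $\cO$, by Hensel's lemma. Then $q_a(1,x)$ is a unit for every $x\in\cO^7$, so $F^\circ(\cO)=V(\cO)=\A^7(\cO)$. Thus both maps $(F^\circ)^\flat\leftarrow V^\flat\to(\A^7)^\flat$ are isomorphisms.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
By Prop.~\ref{stable}, only contractibility is left. It is preserved by extension of the ground field, so we may assume that $k$ is a prime field, hence perfect.

Let $S=\A^{7+r}$ have coordinates $(a,b,t,v)$. Let $X^\circ\subset X$ be the open set where the partial derivatives of $x_7+wfQ$ with respect to $x$ and $w$ do not all vanish. Then $X^\circ\to S$ is smooth. Its fibre over a point $s$ is $\A^7$ if $f(s)=0$. Otherwise the substitution $\lambda=f(s)w$ identifies it with a scheme $F^\circ$ as in Lemma~\ref{pfister}. By Lemma~\ref{fibres}, $X^\circ$ is 1-trivial in $\HH(k)$.

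On $X\sm X^\circ$ we have $1+2wfa_1a_2a_3x_7=0$. So $wfa_1a_2a_3\neq0$ there, and the other derivatives give $x_1=\dots=x_6=0$. Thus $X\sm X^\circ$ has codimension at least 5 in $X$. As $k$ is perfect it has a smooth stratification, and $X$ is 1-trivial by Lemma~\ref{codim}.

In particular the universal $\A^1$-invariant sheaf of sets $\cL(X)$ under $X$ is a point. The sheaves $\pi_0^{\A^1}(X)$ and $\cL(X)$ agree on finitely generated separable extensions of $k$ \cite[Thm.~1.1]{BRS}, and a space whose $\pi_0^{\A^1}$ is trivial on such fields is $\A^1$-connected \cite[Lemma~6.1.3]{Mo1}. So $X$ is $\A^1$-connected. Take the origin as base point.

We now use two theorems of Morel \cite[Ch.~6]{Mo2}, together with \cite{HK} when $k$ is finite. The first says that $\pi=\pi_1^{\A^1}(X)$ is strongly $\A^1$-invariant, so that its Nisnevich classifying space $B\pi$ is a 1-truncated object of $\HH(k)$. The Postnikov map $X\to B\pi$ is an isomorphism on $\pi_1^{\A^1}$, and factors through a point because $X$ is 1-trivial. Hence $\pi$ is trivial. The second is the Hurewicz theorem: if $j\geq2$ and $X$ is $\A^1$-$(j-1)$-connected, then $\pi_j^{\A^1}(X)\cong H_j^{\A^1}(X)$. The reduced $\A^1$-homology of $X$ vanishes by Prop.~\ref{stable}. By induction all homotopy sheaves of $X$ are trivial, and $X$ is $\A^1$-contractible.
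\end{proof}

The surface $W$ remains to be dealt with. That surfaces of this kind become trivial after stabilization is familiar; see \cite{AO}. We need a version with only one factor $\Gm$, and get it from the collapse map that underlies Morel's geometric transfers \cite[Ch.~4]{Mo2}.

\begin{proof}[Proof of Lemma~\ref{surface}]
Put $y=1+t_1t_2$ and $z=1+t_1t_3$, so that $y^2-z^m=t_1$ on $W$. Let $\Gamma\subset\A^2$ be the cuspidal curve $y^2=z^m$. The map $\rho=(y,z):W\to\A^2$ restricts to an isomorphism $W\sm E\to\A^2\sm\Gamma$, and contracts $E$ to the point $(1,1)$. Along $E$ we have $\partial h/\partial t_2=2$. So $W$ is a smooth rational surface.

\emph{Stiffness.} Let $K=k(W)$, and let $t_1,t_2,t_3\in K[\tau]$ define a map sending $0$ to the generic point. None of $y$, $z$, $t_1$, $z-1$ is the zero polynomial, and $t_1$ divides $z-1$. If $z$ is constant, then so are $t_1$ and $y$, and so is the map. Otherwise, choose such a map with $d=\deg z>0$ as small as possible. Then $\deg t_1\leq d$ and $\deg y=md/2$. The polynomials $y^2$, $z^m$, $t_1$ are pairwise coprime, since $y\equiv z\equiv1$ modulo $t_1$.

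The Mason--Stothers theorem \cite{Ma} says that if three coprime polynomials sum to zero, and their derivatives do not all vanish, then each has degree less than the number of distinct roots of their product. Here it would give $md<md/2+d+d$, which is false for $m\geq5$. So the derivatives of $y^2$ and $z^m$ vanish. As $2m\neq0$ in $k$, the characteristic is some $p>0$ and $y,z\in K[\tau^p]$. Then all $t_i$ lie in $K[\tau^p]$, and replacing $\tau^p$ by $\tau$ contradicts the choice of $d$.

\emph{The stable equivalence.} Let $\tilde\Gamma=\{(s^m,s^2,s)\}\subset\A^2\times\A^1$. This is an affine line, finite over $\A^2$. Hence it is closed in $\A^2\times\PP^1$, and it misses $\A^2\times\infty$. For $Y=\A^2$ and $Y=W$, let $\Gamma_Y\subset Y$ and $\tilde\Gamma_Y\subset Y\times\PP^1$ be the preimages of $\Gamma$ and $\tilde\Gamma$. We have collapse maps
\[ c_Y:\ \PP^1\wedge\frac{Y}{Y\sm\Gamma_Y}=\frac{Y\times\PP^1}{\big((Y\sm\Gamma_Y)\times\PP^1\big)\cup(Y\times\infty)}\longrightarrow\frac{Y\times\PP^1}{(Y\times\PP^1)\sm\tilde\Gamma_Y}, \]
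compatible with $\rho$.

Regard $c_Y$ as a map of pointed objects of $\HH(Y)$. Over $Y\sm\Gamma_Y$ both sides are trivial. Stratify $\Gamma_Y$ by $\Gamma\sm0$ and $0$ when $Y=\A^2$, and by $E$ alone when $Y=W$. Over each stratum $Z$, the support of $\tilde\Gamma_Y$ is a section of $Z\times\PP^1\to Z$. Its complement is an $\A^1$-bundle over $Z$ containing $Z\times\infty$, so the pullback of $c_Y$ to $Z$ is an equivalence. The cofibre of $c_Y$ is therefore trivial on all strata, and so trivial by the gluing theorem (i). Hence $c_Y$ is a stable equivalence over $k$.

The scheme $\tilde\Gamma_W$ is defined by $y=s^m$ and $z=s^2$. These equations give $t_1=0$, then $s^m=s^2=1$, then $s=1$. So $\tilde\Gamma_W=E\times1$ is smooth of codimension 2, and $\rho\times\mathrm{id}$ is transverse to $\tilde\Gamma$. By purity, the map from the target of $c_W$ to that of $c_{\A^2}$ is
\[ (\PP^1)^{\wedge2}\wedge E_+\longrightarrow(\PP^1)^{\wedge2}\wedge\tilde\Gamma_+ , \]
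an equivalence because $E$ and $\tilde\Gamma$ are affine lines. So the map between the sources is a stable equivalence. Since $W\sm E\cong\A^2\sm\Gamma$, the same holds for $\PP^1\wedge W_+\to\PP^1\wedge\A^2_+$. The composite $E\to W\to\A^2$ is an $\A^1$-equivalence, and the lemma follows.
\end{proof}

With this, the proof of Thm.~\ref{main} is complete.

\section{Beyond chains of lines}
Stiffness rules out a good deal more than chain connectedness.

\begin{prop}\label{conseq}
Let $X$ be one of the $\A^1$-contractible varieties of Thm.~\ref{main}.

\textup{(a)} No morphism $\A^N\to X$ has a rational section. In particular, $X$ is not a retract of an affine space, and no torsor over $X$ under a split unipotent group is an affine space.

\textup{(b)} $X$ has no nonempty open subset of the form $C\times\A^1$, and no nontrivial action of $\mathbb{G}_a$.

\textup{(c)} If $Y$ is an affine variety with $Y\times\A^N\cong X\times\A^N$, then $Y\cong X$.
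\end{prop}

\begin{proof}
Let $K=k(X)$. (a) A rational section lifts the generic point to $\A^N(K)$. The straight line from this lift to the origin would join the generic point of $X$ to a $k$-point. Torsors under split unipotent groups have rational sections.

(b) Translation along $\A^1$, or the group action, would move the generic point along a nonconstant map $\A^1_K\to X_K$.

(c) Identify $\cO(X)[s_1,\dots,s_N]$ with $\cO(Y)[s'_1,\dots,s'_N]$. The generic point of $X$ is isolated over $K(s_1,\dots,s_N)$. So translation in each $s'_i$ fixes $\cO(X)$, which gives $\cO(X)\subset\cO(Y)$. The two rings have the same transcendence degree, and $\cO(X)$ is algebraically closed in the polynomial ring over it. Hence they are equal.
\end{proof}

Since one application of naive homotopy is not enough, one may ask how many are. For a Nisnevich sheaf of sets $\mathcal{F}$, let $\cS(\mathcal{F})$ be the sheafification of the presheaf that sends $U$ to the quotient of $\mathcal{F}(U)$ by the homotopies in $\mathcal{F}(U\times\A^1)$. The colimit of the iterates $\cS^n(\mathcal{F})$ is the universal $\A^1$-invariant quotient $\cL(\mathcal{F})$ \cite{BHS}, which agrees with $\pi_0^{\A^1}(\mathcal{F})$ on fields \cite{BRS}. On fields, one step suffices for proper varieties \cite{AM,BHS} and two for affine quadrics \cite{BG}. Gupta \cite{Gu} showed that no number of steps works for all varieties at once. Balwe and Gupta \cite[\S1]{BG} ask whether each variety has a bound of its own.

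\begin{prop}\label{tower}
Let $k$ have characteristic 0. There is a principal open subset $Y$ of an affine space such that $\cS^n(Y)(k)\to\cL(Y)(k)=\pi_0^{\A^1}(Y)(k)$ is not injective for any $n$.
\end{prop}

\begin{proof}
We first build a singular example. Let $T=\Gm^2$, and let $T_j=\{2^j\}\times\Gm$ for $j\geq0$. Let $A=\Gm^3\times\A^1$, with coordinates $(z,u,t,s)$. Let $\Sigma\subset A\amalg\A^2$ be the disjoint union of three closed subvarieties, mapped to $T$ as follows:
\begin{align*}
\{t=1,\ s=0\}\subset A &\quad\text{by } (2z,u),\\
\{(t-1)s=1\}\subset A &\quad\text{by } (z,t),\\
\{xy=1\}\subset\A^2 &\quad\text{by } (1,x).
\end{align*}
Together with a closed embedding of $\Sigma$ in some $\A^N$, this makes $\Sigma$ a closed subscheme of $T\times\A^N$. Glue $A\amalg\A^2$ to $T\times\A^N$ along $\Sigma$. The result is an affine scheme $V$ of finite type, which is the union of the closed subschemes $A$, $\A^2$ and $T\times\A^N$. We show that each $T_j$ is eventually collapsed, but that the collapse advances by at most one value of $j$ per iteration.

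\emph{Each $T_j$ maps to a point of $\cL(V)$.} By $\A^1$-invariance, the maps from $\A^2$, $T\times\A^N$ and $A$ to $\cL(V)$ factor through a point $*$, a map $e:T\to\cL(V)$ and a map $g:\Gm^3\to\cL(V)$ respectively. The gluing says that $e=*$ on $T_0$, that $g(z,u,t)=e(z,t)$ on the open set $t\neq1$, and that $g(z,u,1)=e(2z,u)$. Suppose that $e=*$ on $T_j$. Then the section $g(2^j,u,t)$ over $\Gm\times\Gm$ and the section $*$ over $\Gm\times(\A^1\sm1)$ patch to a section over $\Gm\times\A^1$. Its values at $t=0$ and $t=1$ agree, so $e=*$ on $T_{j+1}$.

\emph{Distinct $k$-points of $T_{n+1}\times0$ remain distinct in $\cS^n(V)$.} Let $L/k$ be a finitely generated field. Let $T^{(n)}(L)$ be the set $T(L)$ with $T_0(L)\cup\dots\cup T_n(L)$ collapsed to a point $*$. Define $c_n:V(L)\to T^{(n)}(L)$ to be the projection on $T\times\A^N$, to be $*$ on $\A^2$, and on $A$ to be
\[ c_n(z,u,t,s)=\begin{cases}(z,t)&\text{if }t\neq1,\\ (2z,u)&\text{if }t=1.\end{cases} \]
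These agree on $\Sigma$ and commute with extensions of $L$. We claim that $c_n$ factors through $\cS^n(V)(L)$ for all $L$. This is clear for $n=0$. Assume it for $n$, and let $\phi\in\cS^n(V)(\A^1_L)$. Lift $\phi$ to maps $\phi_i:U_i\to V$, where the $U_i$ are connected and form a Nisnevich cover of $\A^1_L$. Each $\phi_i$ lands in one of the three pieces of $V$. Let $\gamma\in T^{(n)}(L(\tau))$ be the value of $c_n$ on $\phi$ at the generic point. It is enough to show that $c_{n+1}(\phi_i(p))$ is the same for all $i$ and all $p\in U_i(L)$.

Suppose that $\gamma=*$. Then for each $i$ there is a $j\leq n$ such that $\phi_i$ lands in $\A^2$, in $T_j\times\A^N$, in $\{z=2^j\}\subset A$, or in $\{t=1,\ 2z=2^j\}\subset A$. On all four of these, $c_{n+1}=*$.

Suppose that $\gamma\neq*$. Its two coordinates pull back to units on every $U_i$. So they are units on $\A^1_L$, hence constants. If $\phi_i$ lands in $A$, it follows that $t$ is constant along $\phi_i$, being either 1 or the second coordinate of $\gamma$. Thus $c_n(\phi_i(p))=\gamma$ for all $i$ and $p$. This proves the claim, and $c_n$ is injective on $T_{n+1}(k)$.

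\emph{Passage to a smooth variety.} Embed $V$ in an affine space with equations $f_1,\dots,f_l$, and let $Y$ be the open set where $\prod(1-f_i)\neq0$. Then $V$ is the fibre over the identity of the map $(1-f_i)_i:Y\to\Gm^l$. Since the sheaf $\Gm^l$ is $\A^1$-invariant, a homotopy in any sheaf over it has constant image there. As sheafification is exact, it follows by induction that $\cS^n(V)$ is the fibre of $\cS^n(Y)\to\Gm^l$ over the identity. In particular $\cS^n(V)\to\cS^n(Y)$ is injective. Any two distinct $k$-points of $T_{n+1}\times0$ are therefore distinct in $\cS^n(Y)$ and equal in $\cL(Y)$.
\end{proof}

The variety $Y$ has nonconstant units, so it is not $\A^1$-connected. For smooth $\A^1$-connected complex varieties, Thm.~\ref{main} shows that one application of $\cS$ does not always suffice on fields. I do not know whether two always do.

\end{document}
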